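\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\bPhi}{\bm{\Phi}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert_2}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[Sparse recovery with linear decoding time]{Approximate Sparse Recovery: Optimal Measurements and Linear Decoding Time with High Probability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In $\ell_2/\ell_2$ \emph{sparse recovery}, a random $m$-by-$N$ matrix $\bPhi$ is applied to a signal $\x$. From $\bPhi\x$, a decoder must produce $\widehat\x$ with $\norm{\x-\widehat\x}\le(1+\epsilon)\norm{\x-\x_k}$, where $\x_k$ keeps the $k$ largest entries of $\x$. Gilbert, Li, Porat and Strauss did this in sublinear time with the optimal $m=O((k/\epsilon)\log(N/k))$. Nakos and Song lowered the time to $O(m\log(N/k))$. Fischer and Nakos reached time $O(m)$, but with $O((k/\epsilon)\log N)$ rows. All three guarantees hold with constant probability.

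We give a system with $m=O((k/\epsilon)\log(N/k))$ rows, $O(\log(N/k))$ non-zeros per column, worst-case decoding time $O(m)$, and failure probability $N^{-c}$ for any constant $c$. It tolerates noise in the measurements without the $\log k$ loss of Gilbert et al. The same construction gives the $\ell_\infty/\ell_2$ guarantee with high probability, using $O(k\log N)$ rows and $O(k\log N)$ decoding time. Finally, we prove that for constant $\epsilon$ our column sparsity is the best possible for a system with the optimal number of rows.
\end{abstract}

\maketitle

\section{Introduction}

A network monitor looking for its largest flows and a laboratory screening pooled samples face the same task. There is a long vector $\x\in\mathbb{R}^N$, of which about $k$ entries matter. We can afford only a short linear summary $\y=\bPhi\x$, and from it we want a sparse vector $\widehat\x$ with
\[
\norm{\x-\widehat\x}\le(1+\epsilon)\norm{\x-\x_k}.
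\]
The matrix is random, and the guarantee should hold with good probability for each fixed signal. A system has four costs: (i) the number $m$ of rows, (ii) the decoding time, (iii) the number of non-zeros per column, which governs encoding and update time, and (iv) the failure probability.

Price and Woodruff~\cite{PW} showed that $m=\Omega((k/\epsilon)\log(N/k))$ is necessary once $\epsilon$ exceeds roughly $\sqrt{k\log N/N}$. Gilbert, Li, Porat and Strauss~\cite{GLPS} attain this number of rows with decoding time $(k/\epsilon)\log^{O(1)}N$ and success probability $3/4$. Later work improved their theorem in three incomparable ways, listed in Figure~\ref{fig:prior}. Larsen, Nelson, Nguyen and Thorup~\cite{LNNT} succeed with high probability, but have $\log N$ in place of $\log(N/k)$ and a polylogarithmic overhead in time. Nakos and Song~\cite{NS} keep the optimal number of rows and decode in time $O(m\log(N/k))$. Fischer and Nakos~\cite{FN} decode in time $O(m)$ with $m=O((k/\epsilon)\log N)$. They remark that their method seems unable to reach $\log(N/k)$, and they mention a smaller failure probability as future work.

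\begin{figure}[ht]
\centering\footnotesize
\begin{tabular}{|c|c|c|c|c|}
\hline
Paper & Measurements & Column sparsity & Decoding time & Failure prob.\\
\hline
\cite{CCF} & $(k/\epsilon)\log N$ & $\log N$ & $N\log N$ & $N^{-c}$\\
\cite{GLPS} & $(k/\epsilon)\log(N/k)$ & $\log^2k\,\log(N/k)$ & $(k/\epsilon)\log^{O(1)}N$ & constant\\
\cite{LNNT} & $(k/\epsilon)\log N$ & $\log N$ & $(k/\epsilon)\log^{O(1)}N$ & $N^{-c}$\\
\cite{NS} & $(k/\epsilon)\log(N/k)$ & $\log(N/k)$ & $(k/\epsilon)\log^2(N/k)$ & constant\\
\cite{FN} & $(k/\epsilon)\log N$ & $\log N$ & $(k/\epsilon)\log N$ & constant\\
\hline
Theorem~\ref{thm:main} & $(k/\epsilon)\log(N/k)$ & $\log(N/k)$ & $(k/\epsilon)\log(N/k)$ & $N^{-c}$\\
\hline
\end{tabular}
\caption{Systems with the $\ell_2/\ell_2$ guarantee. Constant factors are omitted.}
\label{fig:prior}
\end{figure}

We obtain the best entry of every column at once. Throughout, $c$ is any fixed positive integer, hidden constants may depend on $c$, and $L=\lceil\log_2(2N/k)\rceil$.

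\begin{thm}\label{thm:main}
Let $1\le k\le N$ and $k/N\le\epsilon\le1$. There is a random matrix $\bPhi$ with $m=O((k/\epsilon)L)$ rows and $O(L)$ non-zeros per column, and a decoder with worst-case running time $O((k/\epsilon)L)$, with the following property. For each $\x\in\mathbb{R}^N$ and $\nu\in\mathbb{R}^m$, the decoder maps $\bPhi\x+\nu$ to a $2k$-sparse vector $\widehat\x$ such that, with probability at least $1-N^{-c}$,
\[
\norm{\x-\widehat\x}^2\le(1+\epsilon)\norm{\x-\x_k}^2+\epsilon\,\frac{\norm{\nu}^2}{L}.
\]
The matrix is scaled so that $\E\norm{\bPhi\x}^2=O(L)\norm{\x}^2$ for every $\x$.
\end{thm}

In the normalization of~\cite{GLPS} we have $\Vert\bPhi\Vert_{2\leadsto2}=O(\sqrt L)$, so measurement noise adds $O(\sqrt\epsilon)\norm{\nu}/\Vert\bPhi\Vert_{2\leadsto2}$ to the error. For constant $\epsilon$, this removes the factor $\log k$ from their bound.

With other parameters, the construction gives an entrywise guarantee. With this number of rows and this failure probability, the best earlier decoding time we know of is $k\log^{O(1)}N$~\cite{LNNT}.

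\begin{thm}\label{thm:hh}
Let $1\le k\le N$ and $N\ge2$. There is a random matrix with $O(k\log N)$ rows and $O(\log N)$ non-zeros per column, and a decoder with worst-case running time $O(k\log N)$, such that for each $\x$ the output is an $O(k)$-sparse vector $\z$ satisfying
$\Vert\x-\z\Vert_\infty\le\norm{\x-\x_k}/\sqrt k$
with probability at least $1-N^{-c}$.
\end{thm}

Lastly, the columns cannot be made sparser. Related lower bounds are known for restricted isometries~\cite{NN} and for support recovery with particular sparse ensembles~\cite{WWR}. Ours covers every distribution on real matrices.

\begin{thm}\label{thm:lower}
Let $N\ge256k$. Suppose a system with $m$ rows and at most $\Delta$ non-zeros per column achieves $\norm{\x-\widehat\x}\le2\norm{\x-\x_k}$ with probability $3/4$ for each $\x$. Then
\[
\Delta\log\Big(2+\frac{m}{k\Delta}\Big)=\Omega(\log(N/k)).
\]
In particular, $m=O(k\log(N/k))$ forces $\Delta=\Omega(\log(N/k))$.
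\end{thm}

Our matrices have Gaussian entries, as in~\cite{NS}. As in~\cite{LNW}, we use full randomness and do not charge for storing it. Thus Theorem~\ref{thm:hh}, unlike the result of~\cite{LNNT}, is not a small-space streaming algorithm. For large $k$, Li, Nakos and Woodruff~\cite{LNW} obtain failure probabilities below $N^{-c}$ with denser matrices and slower decoders. Those results are incomparable with ours.

We use several known ideas. From~\cite{NS} we take a threshold obtained by subsampling, and Gaussian coefficients, which keep large entries from masking one another. We cut an encoded index into pieces and link the pieces along an expander, following~\cite{GLPS2,LNNT}. The reduction to small subproblems and the use of graph clustering come from~\cite{LNNT}. Our interval trees are the binary splitting scheme of~\cite{CN,PS}, and our estimator is a version of Price's peeling algorithm~\cite{Price}. The improvements come from the following additions.
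\begin{itemize}
\item We link few long pieces, and recurse a constant number of times. A clustering algorithm that works locally then costs no more than reading the pieces.
\item At the bottom of the recursion there are many tiny problems with Boolean inputs. One circuit solves them all, so we evaluate it on a word's worth of problems at a time. This device is known as bit-slicing~\cite{Biham}.
\item When $k$ is close to $N$, the linked scheme misses a $(k/N)^{\Theta(1)}$ fraction of the large entries, and our bound on this does not improve with their size. An interval tree is unreliable on moderate entries but very reliable on huge ones. Running both multiplies the two miss probabilities, which is enough to avoid iterating on a residual signal.
\end{itemize}

Section~\ref{sec:prelim} fixes notation and tools, Section~\ref{sec:system} describes the system, and Section~\ref{sec:analysis} proves Theorems~\ref{thm:main} and~\ref{thm:hh}. The Appendix proves the clustering lemma and Theorem~\ref{thm:lower}.

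\section{Preliminaries}\label{sec:prelim}

\subsection{Vectors}
We write $x(i)$ for the entry of $\x$ in position $i\in[N]$. The vector $\x|_T$ agrees with $\x$ on $T$ and is zero elsewhere, and $\x_k$ is the restriction of $\x$ to $k$ positions of largest magnitude. Logarithms are in base~2.

\subsection{Matrices}
A \emph{test} of a set $S\subseteq[N]$ is a row with fresh independent standard Gaussians on $S$ and zeros elsewhere. A \emph{labeling} is a map $f$, not necessarily injective, from a subset of $[N]$ to a finite set of labels. A \emph{table} for $f$ with $B$ buckets sends each label to an independent uniform bucket. For each bucket it has one test, of the set of positions whose label was sent there.

To form a \emph{shift partition} of an ordered set into $G$ parts, cut the set into runs of $G$ consecutive elements, the last possibly shorter. Each run draws an independent uniform shift $r$ and puts its $j$th element in part $j+r\bmod G$. A given part receives at most one element of each run, each with probability $1/G$, independently across runs. We index the elements of a part by their run numbers. Converting between an element and its part and index takes constant time.

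\subsection{Model and tools}
The decoder is a RAM with words of $\Theta(\log N)$ bits. Arithmetic and comparisons on measurements take unit time, as does looking up a random choice made in building $\bPhi$.

We use two tail bounds. Suppose $0\le Z_j\le M$ and $\E[Z_j\mid Z_1,\dots,Z_{j-1}]\le\mu_j$, for constants $\mu_j$ with sum at most $\mu$. Since $e^z\le1+2z$ on $[0,1]$, Markov's inequality gives
\begin{equation}\label{eq:chernoff}
\Pr\Big[\sum\nolimits_jZ_j>2\mu+tM\Big]\le e^{-t}.
\end{equation}
If each of $R$ events has probability at most $q\le1$ given the outcomes of the earlier ones, then a union bound over subsets gives
\begin{equation}\label{eq:many}
\Pr[\text{at least $r$ of them occur}]\le2^Rq^r.
\end{equation}

Besides linear-time selection, we use four standard results.

\emph{Codes}~\cite{Spielman}. There is a constant $\kappa>0$ such that, for each $\ell$, an explicit code $\mathrm{Enc}\colon\{0,1\}^\ell\to\{0,1\}^{O(\ell)}$ can be decoded from a $\kappa$ fraction of errors in time $O(\ell)$. We fix $\beta=\min(\kappa/18,1/100)$.

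\emph{Expanders}~\cite{Alon}. There are constants $d,D_0$ such that, for each $D\ge D_0$, an explicit simple $d$-regular graph $F_D$ on $[D]$ has second eigenvalue at most $\beta d/2$. By the expander mixing lemma, for non-empty $X\subseteq[D]$,
\begin{equation}\label{eq:mix}
\text{if $F_D[X]$ has average degree at least $\zeta d$, then }|X|\ge(\zeta-\beta/2)D.
\end{equation}
The codes and expanders we need are built along with the matrix, in time $\log^{O(1)}N$.

\emph{Sparse cuts} (Cheeger's inequality, see~\cite{Mohar}). The ratio of a cut is the number of crossing edges divided by the size of the smaller side. In a graph of maximum degree at most $d$ and minimum ratio $h$, spectral partitioning finds a cut of ratio at most $3\sqrt{dh}$ in deterministic polynomial time.

\emph{Circuits}~\cite{PF}. A deterministic polynomial-time algorithm on inputs of a given length can be converted, in polynomial time, to a Boolean circuit of polynomial size.

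Say that a graph $\Gamma$ \emph{lies over} $F_D$ if each vertex has a layer in $[D]$, each edge joins layers that are adjacent in $F_D$, and no vertex has two neighbors in one layer. Put $\varphi=1/(4d+4)$ and $\rho=\beta\varphi^2/(9d)$. A \emph{cluster} is a non-empty set $C$ of vertices in distinct layers such that $\Gamma[C]$ has minimum degree at least $(1-\beta)d$ and at most $\rho D$ edges leave $C$. The following local variant of~\cite[Theorem 1]{LNNT} is proved in the Appendix.

\begin{lemma}\label{lem:cluster}
Given $\Gamma$ lying over $F_D$, we can find in deterministic time $|V(\Gamma)|\,D^{O(1)}$ a family of disjoint vertex sets, each of size at least $D/2$, such that for every cluster $C$ some member $U$ has $|U\cap C|\ge(1-4\beta)D$ and $|U\setminus C|\le5\beta D$.
\end{lemma}

\section{Sparse recovery system}\label{sec:system}

The system has integer parameters $1\le k\le K\le N$. For Theorem~\ref{thm:main} we will take $K=\Theta(k/\epsilon)$. Fix
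\[
\gamma=2^{-9},\qquad\alpha=\gamma/32,\qquad p=10(c+2).
\]
The integer constants $a,A,1/\eta,C_0,C_1$ are chosen in this order, each large enough in terms of the earlier ones. Only $C_0$ and $C_1$ depend on $c$. By padding the signal with zeros, we may assume that $N$ exceeds any given constant. Set
\[
(G,t_0)=\begin{cases}(1,1)&\text{if }k\le N^{0.9},\\(\lceil\sqrt N\rceil,N^{0.1})&\text{otherwise,}\end{cases}
\qquad W_0=\lceil C_0K/G\rceil,\qquad\ell_0=C_0L.
\]
In both cases $2^Lt_0\ge N^{0.1}$. If $G>1$, then $K/G\ge N^{0.4}/2$.

\subsection{Measurement matrix}
The matrix stacks a \emph{threshold} matrix, an \emph{identification} matrix, an \emph{estimation} matrix and some padding rows, and permutes the rows by a uniformly random $\mathbf P$:
\[
\bPhi=\mathbf P\begin{bmatrix}\bPhi^{\rm thr}\\ \bPhi^{\rm id}\\ \bPhi^{\rm est}\\ \mathbf 0\end{bmatrix}.
\]
Let $Q=\lceil C_0\log N\rceil$. We pad just enough that at least half of the rows are padding and $m\ge\max(2KL,4Q/\gamma)$. All random choices below are independent.

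\subsubsection*{Threshold matrix}
This consists of $Q$ tests. Each includes every position independently with probability $\alpha/(16K)$. If $G>1$ and some column has more than $p$ non-zeros, we replace $\bPhi^{\rm thr}$ by zero and count this as a failure. It has probability at most $N(Q/K)^p\le N^{-c-1}$.

\subsubsection*{Finders}
The identification matrix is built from \emph{finders}. An $(\ell,W)$-finder is applied to a labeling $f$ with labels in $\{0,1\}^\ell$. Informally, it lists the labels of the large entries when there are at most about $W$ of them. An \emph{$(\ell,W)$-filter} consists of $3\ell$ tables for $f$, each with $B$ buckets, where $B$ is the least power of two that is at least $W/\gamma$. There are three kinds of finder.
\begin{itemize}
\item An \emph{exhaustive} $(\ell,W)$-finder is just a filter.

\item A \emph{linked} $(\ell,W)$-finder has a parameter $D$ with $D_0\le D\le\ell$ and $W\le2^b$, where $b=\lceil\ell/D\rceil$. For each label $u$ and each edge $e$ of $F_D$, draw a uniform \emph{name} $n_e(u)\in\{0,1\}^{ab}$. Cut $\mathrm{Enc}(u)$ into $D$ pieces whose lengths differ by at most one. For $v\in[D]$, the \emph{symbol} $f_v(u)$ consists of the $v$th piece and the $d$ names $n_e(u)$ with $e\ni v$, padded to $Ab$ bits. The finder consists of a filter for $f$ and $D$ children. Child $v$ is an $(Ab,W)$-finder for the labeling $f_v\circ f$.

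\item A \emph{split} $(s,W)$-finder requires $W\le2^s$. It assigns each label independently to one of $\lceil W/s\rceil$ children. Each child is a $(3s,W')$-finder, $W'=\min(W,5s)$, for the positions whose labels it received. The labels are padded to $3s$ bits.
\end{itemize}

For $W\le4\ell_0$, we combine these into the \emph{fast} $(\ell_0,W)$-finder. Let $D=\lfloor\ell_0^\eta\rfloor$. Use linked finders with this $D$ recursively, until the label length $s$ is less than $D^A$. At that point use split finders. Their children, the \emph{small} finders, are linked finders with parameter $D'=\lfloor3s/\lceil\log5s\rceil\rfloor$ and exhaustive children.

These choices are admissible when $C_0$ is large. While $\ell\ge D^A$ we have $b\ge D$, and $W\le4\ell_0\le2^D$. The final length also satisfies $s\ge D$. In a small finder, $\log5s\le b=O(\log s)$. Each of the upper levels shrinks the label length from $\ell$ to $Ab\le2A\ell/D\le\ell/\sqrt D$. Hence \emph{the recursion has constant depth} $O(1/\eta)$.

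\subsubsection*{Identification matrix}
Take a shift partition of $[N]$ into $G$ \emph{blocks}. A block has at most $2N/G\le2^LW_0$ positions. For each block we include the following rows.
\begin{itemize}
\item Take a shift partition of the block into $\lceil W_0/\ell_0\rceil$ \emph{groups}, and label each position by its index in its group. There are at most $2^L\ell_0\le2^{\ell_0}$ indices. Each group gets a fast $(\ell_0,\min(W_0,4\ell_0))$-finder.
\item If $G>1$, add $p$ \emph{interval trees}. A tree has levels $j=L,\dots,0$. Level $j$ labels each position by the dyadic interval of length $2^j$ that contains its index in the block. It consists of one table with $B_0=W_0/\gamma$ buckets.
\end{itemize}

\subsubsection*{Estimation matrix}
Take a \emph{new} shift partition of $[N]$ into $G$ blocks. Each block gets $R=2pL+1$ repetitions of the following matrix. There are $B_1=\lceil C_1K/G\rceil$ left rows and $B_1$ right rows. Each position $i$ of the block picks a uniform left row, a uniform right row and a uniform sign $\sigma_i$. Its column has $\sigma_i$ in those two rows and zero elsewhere.

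\subsection{Measurements}
The decoder receives $\y=\bPhi\x+\nu$ and undoes $\mathbf P$. It sets the \emph{threshold} $\tau$ to four times the $\lceil\alpha Q\rceil$th largest magnitude among the threshold measurements. A test in $\bPhi^{\rm id}$ is \emph{positive} if its measurement exceeds $\tau$ in magnitude, and \emph{negative} otherwise. Identification uses only these bits. A label \emph{passes} a filter if its bucket is positive in more than half of the tables.

\subsection{Decoding}\label{sec:decoding}
An exhaustive finder tries every label and returns those that pass. A split finder returns the union of its children's outputs. A linked finder proceeds as follows.
\begin{enumerate}
\item Create a vertex in layer $v$ for each symbol returned by child $v$. Delete all vertices that share their name on some edge $e$ with another vertex of the same layer.
\item For each edge $e=vv'$ of $F_D$, join the vertices in layers $v$ and $v'$ that have the same name on $e$. The resulting graph $\Gamma$ lies over $F_D$.
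\item Apply Lemma~\ref{lem:cluster}. For each set $U$ it returns, form a word by taking in each layer the piece carried by some vertex of $U$, or an arbitrary piece if there is none. Decode the word to a candidate label.
\item Return the candidates that pass the filter.
\end{enumerate}
Every finder removes duplicates and truncates its output to $W/\gamma$ labels.

An interval tree starts with all intervals of level $L$ as candidates. At each level, the candidates in positive buckets survive. If more than $B_0/2$ survive, the tree gives up and returns nothing. Otherwise their halves are the next candidates. The tree returns the survivors of level $0$.

Let $\Lambda$ be the set of valid positions returned by the fast finders and the trees. Because of the truncations, $|\Lambda|=O(GW_0)=O(K)$ always.

In each repetition of the estimation matrix, regard the rows as vertices and the block's members of $\Lambda$ as edges of a bipartite multigraph. Each vertex holds its measurement. In every component that is a tree, repeatedly take a leaf, with value $y$ and edge $i$. Estimate $x(i)$ by $\sigma_iy$, subtract $y$ from the other endpoint, and delete the leaf. Edges in other components get the estimate $0$. The output $\z$ is zero outside $\Lambda$. For $i\in\Lambda$, the entry $z(i)$ is the median of the $R$ estimates of $x(i)$.

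\section{Analysis}\label{sec:analysis}

We first bound the error of $\z$ and then account for the costs.

\subsection{Correctness}
Fix $\x$ and $\nu$. The error per entry will be measured in units of $\theta$, where
\[
\theta^2=\frac{\norm{\x-\x_K}^2}{K}+\frac{\norm{\nu}^2}{KL}.
\]
Both upper bounds follow from one statement.

\begin{thm}\label{thm:core}
The system of Section~\ref{sec:system} has $O(KL)$ rows, $O(L)$ non-zeros per column and worst-case decoding time $O(KL)$. For a constant $C_*\ge1$, with probability at least $1-N^{-c}$,
\[
\norm{(\x-\z)|_T}^2\le C_*k\theta^2\qquad\text{for all $T\subseteq[N]$ with $|T|\le k$.}
\]
\end{thm}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:hh}]
In both cases $K=O(N)$, so we may pad the signal to make $K\le N$. For Theorem~\ref{thm:hh}, apply Theorem~\ref{thm:core} with $\nu=0$ and with $(1,\lceil C_*k\rceil)$ in place of $(k,K)$.

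For Theorem~\ref{thm:main}, take $K=\lceil18C_*k/\epsilon\rceil$. As in~\cite{PW}, output $\widehat\x=\z|_T$, where $T$ holds the $2k$ largest entries of $\z$. Put $\delta^2=2C_*k\theta^2$, so that $\x-\z$ has norm at most $\delta$ on any $2k$ positions. Let $S$ hold the $k$ largest entries of $\x$, and put $X=S\setminus T$ and $Y=T\setminus S$. Then $|Y|=|X|+k\ge2|X|$, so $\norm{\z|_X}\le\norm{\z|_Y}/\sqrt2$. It follows that $\norm{\x|_X}\le\norm{\x|_Y}/\sqrt2+2\delta$, and so $\norm{\x|_X}^2\le\norm{\x|_Y}^2+8\delta^2$. Therefore
\[
\norm{\x-\widehat\x}^2\le\delta^2+\norm{\x-\x_k}^2+\norm{\x|_X}^2-\norm{\x|_Y}^2\le\norm{\x-\x_k}^2+9\delta^2.
\]
Here $9\delta^2\le\epsilon K\theta^2\le\epsilon\norm{\x-\x_k}^2+\epsilon\norm\nu^2/L$. Finally, given the support of $\bPhi$, the non-zeros in a row are independent with mean $0$ and variance $1$. This gives $\E\norm{\bPhi\x}^2=O(L)\norm\x^2$.
\end{proof}

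We turn to Theorem~\ref{thm:core}. Below, \emph{with high probability} means with probability $1-O(N^{-c-1})$. We invoke a constant number of such events.

We reveal the components of $\bPhi$ one at a time, together with the places that $\mathbf P$ gives to their rows. The threshold matrix comes first, and the padding rows are never revealed. Whatever has been revealed, the next row is placed uniformly among at least $m/2$ free places. In particular, the entry of $\nu$ added to it has conditional second moment at most
\begin{equation}\label{eq:noise}
2\norm\nu^2/m\le\norm\nu^2/(KL).
\end{equation}
Every bound below for a component holds conditionally on all that was revealed before it. This is what allows us to apply~\eqref{eq:chernoff} and~\eqref{eq:many}, and to multiply failure probabilities.

The main part of the proof is the following claim about identification. Steps 1--3 establish it, and Step 4 handles estimation.

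\begin{claim}\label{claim}
With high probability, every $i\notin\Lambda$ has $|x(i)|=O(t_0\theta)$, and every $T\subseteq[N]$ has $\norm{\x|_{T\setminus\Lambda}}^2=O((|T|+k)\theta^2)$.
\end{claim}

\step{Step 1. Calibrate the tests.}
The \emph{load} of a position is $w(i)=\min(1,4x(i)^2/\tau^2)$. When $\tau=0$, this means $1$ on the support of $\x$ and $0$ elsewhere. Write $w(S)=\sum_{i\in S}w(i)$.

\begin{lemma}\label{lem:threshold}
With high probability, (i) $\tau=O(\theta)$, (ii) $w([N])\le128K/\alpha$, and (iii) at most $\gamma m/2$ entries of $\nu$ exceed $\tau/2$ in magnitude.
\end{lemma}

\begin{proof}
We analyze $\bPhi^{\rm thr}$ before its possible replacement by zero. A threshold test meets the $K$ largest entries with probability at most $\alpha/16$. By~\eqref{eq:noise}, the other entries and the noise together contribute a second moment of at most $\theta^2$. So the measurement exceeds $4\theta/\sqrt\alpha$ in magnitude with probability at most $\alpha/8$. By~\eqref{eq:chernoff}, at most $\alpha Q/2$ measurements do so, except with probability $e^{-\alpha Q/4}$. This proves (i).

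For the other parts, suppose that each threshold measurement has magnitude at least $r$ with conditional probability at least $4\alpha$. The number that do then dominates a binomial variable of mean $4\alpha Q$. By the Chernoff bound, $\tau\ge4r$ with high probability.

Part (ii) is trivial if $\x$ has at most $128K/\alpha$ non-zeros. Otherwise choose $r>0$ with $\sum_i\min(1,x(i)^2/(4r^2))=128K/\alpha$. The part of this sum sampled by a test has mean $8$ and variance at most $8$, so it is at least $1$ with probability at least $1/2$. In that case the measurement is a shifted Gaussian of variance at least $4r^2$, and it has magnitude at least $r$ with probability at least $1/2$. Hence $\tau\ge4r$ with high probability, which gives (ii).

For (iii), let $r$ be the $\lceil\gamma m/2\rceil$th largest magnitude in $\nu$. Since $Q\le\gamma m/4$, each threshold row receives noise of magnitude at least $r$ with conditional probability at least $\gamma/4$. The signal part is symmetric, so the measurement has magnitude at least $r$ with probability at least $\gamma/8=4\alpha$. Again $\tau\ge4r$ with high probability.
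\end{proof}

Fix a threshold satisfying Lemma~\ref{lem:threshold}. For any later test of a set $S$, and any $i\in S$ with $x(i)\ne0$,
\begin{equation}\label{eq:test}
\Pr[\text{positive}]\le w(S)+\gamma,\qquad\Pr[\text{negative}]\le\tau/|x(i)|.
\end{equation}
Indeed, the signal part exceeds $\tau/2$ in magnitude with probability at most $w(S)$, by Chebyshev's inequality. The noise does so with probability at most $\gamma$, by (iii). For the second bound, condition on everything except the Gaussian coefficient of $x(i)$, whose density is less than $1/2$.

\step{Step 2. Find the strong labels.}
Call a position \emph{strong} if $|x(i)|>\tau/\gamma$. Under a labeling $f$, the load of a label $u$ is $\min(1,w(f^{-1}(u)))$. The label is \emph{strong} if a strong position carries it, and \emph{visible} if its load is at least $\gamma$. A finder \emph{succeeds} if it returns all strong labels and only visible labels.

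\begin{lemma}\label{lem:finder}
If the labels have total load at most $W$, then an $(\ell,W)$-finder succeeds with probability at least $1-2^{-\ell}$.
\end{lemma}

\begin{proof}
There are at most $W/\gamma$ visible labels, so truncation does not affect a correct output. We use induction on the structure of the finder.

\emph{Filters.} In one table, the bucket of an invisible label has expected load at most $\gamma+W/B\le2\gamma$. By~\eqref{eq:test} it is positive with probability at most $3\gamma$. (Capping the load of a label at $1$ does not invalidate~\eqref{eq:test}.) The bucket of a strong label is negative with probability at most $\gamma$. By~\eqref{eq:many}, either kind of label is misjudged with probability at most $2^{3\ell}(3\gamma)^{3\ell/2}\le2^{-3\ell}$. So, except with probability $2^{-2\ell}$, all strong labels pass and no invisible label does. This settles exhaustive finders.

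\emph{Split finders.} Here $\ell=s$. A child receives expected load at most $s$. By~\eqref{eq:chernoff}, its load exceeds $W'$ with probability at most $e^{-3s}$. There are at most $2^s$ children, so the failure probability is at most $2^s(e^{-3s}+2^{-3s})\le2^{-s}$.

\emph{Linked finders.} Merging labels does not increase the total load, so the induction hypothesis applies to the children. Let $\rho'=\rho/(6d)$. By~\eqref{eq:many}, more than $\rho'D$ children fail with probability at most $2^D2^{-Ab\rho'D}\le2^{-4\ell}$.

Fix a strong label $u$. Call an edge $e$ \emph{crowded} if the labels $u'\ne u$ with $n_e(u')=n_e(u)$ have total load at least $\gamma$. Edges are crowded independently, each with probability at most $W2^{-ab}/\gamma\le2^{(10-a)b}$. So more than $\rho'D$ edges are crowded with probability at most $2^{dD}2^{(10-a)b\rho'D}\le2^{-4\ell}$. Suppose that neither of these two unlikely events occurs. We show that $u$ is a candidate.

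Let $X_0$ be the set of layers that have a failed child or a crowded edge, so $|X_0|\le\rho D/(2d)$. For $v\notin X_0$, child $v$ returns $f_v(u)$. Any other symbol it returns is visible, so it cannot share a name with $f_v(u)$ without crowding that edge. Thus $f_v(u)$ is a vertex of $\Gamma$. Such vertices in adjacent layers are joined.

Starting from $X=X_0$, repeatedly add to $X$ any layer with more than $\beta d$ neighbors in $X$. Suppose $|X_0|\ge1$ layers get added. At that moment $F_D[X]$ has average degree above $\beta d$ and $|X|\le\rho D/d<\beta D/2$, contradicting~\eqref{eq:mix}. So the process ends with $|X|\le\rho D/d$.

Let $C$ consist of the vertices $f_v(u)$ with $v\notin X$. It has minimum degree at least $(1-\beta)d$. The edges leaving it lie over distinct edges of $F_D$ that meet $X$, so there are at most $\rho D$ of them. Hence $C$ is a cluster. The set $U$ given by Lemma~\ref{lem:cluster} yields a word that agrees with $\mathrm{Enc}(u)$ in all but $9\beta D\le\kappa D/2$ pieces. Each piece is at most a $2/D$ fraction of the word, so the word decodes to $u$.

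Summing over $u$ and including the filter, the failure probability is at most $2^\ell\cdot2\cdot2^{-4\ell}+2^{-2\ell}\le2^{-\ell}$.
\end{proof}

\step{Step 3. Bound the energy that is missed.}
With high probability every identification block has load at most $W_0$. For $G=1$ this is Lemma~\ref{lem:threshold}(ii). For $G>1$ it follows from~\eqref{eq:chernoff} with $M=1$ and $t=K/G$. Fix such a partition.

\begin{lemma}\label{lem:miss}
If $1\le t\le t_0$ and $|x(i)|>t\tau/\gamma$, then $\Pr[i\notin\Lambda]\le(2^Lt)^{-p}$.
\end{lemma}

\begin{proof}
Condition on the group of $i$. The other runs contribute to its load independently, with total mean at most $\ell_0$. By~\eqref{eq:chernoff}, the load of the group exceeds $\min(W_0,4\ell_0)$ with probability at most $e^{-\ell_0}$. By Lemma~\ref{lem:finder}, the finders miss $i$ with probability at most $2^{1-\ell_0}$. If $G=1$, then $t=1$ and we are done.

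Let $G>1$, and consider one level of one tree. It has at most $B_0$ candidates, determined by the earlier levels. For any assignment of intervals to buckets, the bounds~\eqref{eq:test} on positive tests sum to at most $W_0+\gamma B_0=2\gamma B_0$. By~\eqref{eq:chernoff}, more than $5\gamma B_0$ buckets are positive with probability at most $e^{-W_0}$. By~\eqref{eq:many} and a union bound, \emph{some} set of $5\gamma B_0$ buckets receives more than $B_0/2$ candidates with probability at most
\[
2^{B_0}\cdot2^{B_0}(5\gamma)^{B_0/2}\le2^{-B_0}\le e^{-W_0}.
\]
So the tree gives up at this level with probability at most $2e^{-W_0}$.

A tree that does not give up misses $i$ only if one of the $L+1$ tests containing $i$ is negative. As $W_0\ge N^{0.4}/2$, a tree therefore misses $i$ with probability at most $(L+1)(\gamma/t+2e^{-W_0})\le2^L/t$. The finders and all $p$ trees miss $i$ with probability at most $2^{1-\ell_0}(2^L/t)^p$. This is at most $(2^Lt)^{-p}$ when $C_0>2p$.
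\end{proof}

The next lemma turns such bounds for single positions into a high-probability bound on energy. It is the reason for using blocks.

\begin{lemma}\label{lem:sum}
Let $[N]$ be divided into $G$ blocks of size at most $2N/G$, and let $\vartheta\ge0$. Let $e(i)\ge0$ be random variables that satisfy, conditionally on their values in earlier blocks,
\[
\Pr[e(i)>t\vartheta]\le(2^Lt)^{-p}\qquad(1\le t\le t_0).
\]
Then, with high probability, $\max_ie(i)\le t_0\vartheta$ and $\sum_{i\in T}e(i)^2\le(|T|+3k)\vartheta^2$ for all $T$.
\end{lemma}

\begin{proof}
The first conclusion fails with probability at most $N\cdot N^{-p/10}=N^{-c-1}$. It implies the second if $t_0=1$ or $\vartheta=0$. Otherwise $k>N^{0.9}$. Let $Y_i=(e(i)/\vartheta)^2$ if $\vartheta<e(i)\le t_0\vartheta$, and $Y_i=0$ otherwise. Conditionally on the earlier blocks,
\[
\E Y_i\le2^{-L}\Big(1+\int_1^\infty2t^{1-p}\,dt\Big)\le2^{1-L}\le k/N.
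\]
The sum of $Y_i$ over one block is at most $M=2N^{0.7}$. Apply~\eqref{eq:chernoff} to the block sums with $t=k/M\ge N^{0.2}/2$. With high probability $\sum_iY_i\le3k$, and the second conclusion follows.
\end{proof}

Apply Lemma~\ref{lem:sum} with $\vartheta=\tau/\gamma=O(\theta)$, taking $e(i)=|x(i)|$ for $i\notin\Lambda$ and $e(i)=0$ for $i\in\Lambda$. Its hypothesis is Lemma~\ref{lem:miss}. This proves Claim~\ref{claim}.

\step{Step 4. Estimate the identified entries.}
Fix $\Lambda$ satisfying Claim~\ref{claim}. Taking for $T$ the $K$ largest entries gives $\norm{\x|_{[N]\setminus\Lambda}}^2=O(K\theta^2)$. With high probability, every estimation block $I$ then has
\begin{equation}\label{eq:block}
|I\cap\Lambda|\le B_1/2\qquad\text{and}\qquad\norm{\x|_{I\setminus\Lambda}}^2\le B_1\theta^2.
\end{equation}
For $G=1$ this holds by the choice of $C_1$. For $G>1$ the two means are $O(K/G)$ and $O(K\theta^2/G)$. Apply~\eqref{eq:chernoff} with $t=N^{0.1}$, and with $M=1$ and $M=O(N^{0.2}\theta^2)$ respectively, and recall that $K/G\ge N^{0.4}/2$. Fix a partition satisfying~\eqref{eq:block}. Note also that $B_1\ge200t_0$.

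\begin{lemma}\label{lem:estimate}
For $i\in\Lambda$ and $1\le t\le t_0$, we have $\Pr[|z(i)-x(i)|>200t\theta]\le(2^Lt)^{-p}$.
\end{lemma}

\begin{proof}
Consider one repetition. Count the walks that traverse the edge $i$ in either direction and continue along $j$ other distinct edges. There are at most $(B_1/2)^j$ choices of edges, and each edge attaches at the required vertex with probability $1/B_1$. So the expected number of such walks is at most $2\cdot2^{-j}$. Summing over $j\ge0$, the component of $i$ has at most $4$ vertices in expectation. If the component has a cycle, then some such walk ends at one of its own earlier vertices. This has probability at most $\sum_{j\ge1}2\cdot2^{-j}(j+1)/B_1=6/B_1$.

Let $\xi_v$ be the contribution to row $v$ from the noise and the positions outside $\Lambda$. By~\eqref{eq:noise} and~\eqref{eq:block}, $\E\xi_v^2\le2\theta^2$ conditionally on the graph. Suppose the component of $i$ is a tree. By induction on the peeling order, the error in the estimate of $x(i)$ is a signed sum of the $\xi_v$ over the vertices on one side of the edge $i$. Counting the error as zero when there is a cycle, its expected magnitude is at most $4\sqrt2\,\theta\le6\theta$.

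So one repetition errs by more than $200t\theta$ with probability at most $6/(200t)+6/B_1\le1/(16t)$. By~\eqref{eq:many}, the median does so with probability at most $2^R(16t)^{-R/2}\le(2^Lt)^{-p}$.
\end{proof}

Apply Lemma~\ref{lem:sum} once more, with $\vartheta=200\theta$, taking $e(i)=|z(i)-x(i)|$ on $\Lambda$ and $e(i)=0$ elsewhere. With high probability, every $T$ with $|T|\le k$ has $\norm{(\x-\z)|_{T\cap\Lambda}}^2=O(k\theta^2)$. Claim~\ref{claim} gives the same bound on $T\setminus\Lambda$. This proves the error bound of Theorem~\ref{thm:core}.

\subsection{Efficiency}

\subsubsection{Number of Measurements}
Call $W\ell$ the \emph{size} of an $(\ell,W)$-finder. Its filter has $O(W\ell)$ rows. The children of a linked finder have total size $DWAb\le2AW\ell$. Those of a split finder have total size $\lceil W/s\rceil W'\cdot3s\le30Ws$. The depth is constant, so all finders within a fast $(\ell_0,W)$-finder have total size $O(W\ell_0)$.

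The fast finders of a block thus use $O(W_0\ell_0)$ rows, and its trees use $O(B_0L)$ rows. An estimation block uses $O(B_1L)$ rows. Over $G$ blocks this is $O(KL)$. Finally $Q=O(KL)$, because $(2N/k)^k\ge2N$. Hence $m=O(KL)$, padding included.

\subsubsection{Encoding and Update Time}
A position lies in $3\ell$ tests of an $(\ell,W)$-filter. It belongs to all $D$ children of a linked finder, whose label lengths total at most $2A\ell$, and to one child of a split finder. By constant depth, it lies in $O(\ell_0)$ tests of its fast finder. It also lies in at most $p(L+1)$ tree tests and in $2R$ estimation rows. It lies in at most $p$ threshold tests if $G>1$, and in at most $Q=O(L)$ if $G=1$. So a column has $O(L)$ non-zeros. With the columns stored as lists, an update takes time $O(L)$ and encoding takes time $O(NL)$.

\subsubsection{Decoding Time}
We show first that a fast $(\ell_0,W)$-finder is decoded in time $O(W\ell_0)$.

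Consider the work of a linked $(\ell,W)$-finder, apart from its children. The graph $\Gamma$ has at most $DW/\gamma$ vertices. Radix sorting the names builds it in time $O(DWb)=O(W\ell)$. Clustering takes time $WD^{O(1)}$, which is $O(WD^A)$ by the choice of $A$. It returns at most $2W/\gamma$ sets, since they are disjoint and have size at least $D/2$. Each candidate is decoded and filtered in time $O(\ell)$, where we stop the code's decoder if it exceeds its time bound. Above the split finders we have $D^A\le\ell$, so the work is proportional to the size of the finder. The same is true of merging the outputs in a split finder, and of the final filtering in a small finder.

It remains to produce the candidates of the small finders. They all have the same parameters $(3s,W')$, with $W'\le5s$. Their exhaustive children have labels of $O(\log s)$ bits. So one deterministic algorithm computes the candidates in time $s^{O(1)}$. Its input consists of $O(W's)$ test outcomes and the $s^{O(1)}$ uniform random bits that define the children's tables. Its output has $O(W's)$ bits. Convert it to a Boolean circuit. The size of the circuit and the time to build it are at most $s^{A'}$, for a constant $A'$ that does not depend on $\eta$. Choose $\eta\le1/(AA')$. Then
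\[
s^{A'}\le D^{AA'}\le\ell_0=O(\omega),
\]
where $\omega=\Theta(\log N)$ is the word length.

Let $n$ be the number of small finders in the fast finder, so $nW's=O(W\ell_0)$. Process them in batches of $\omega$. Keep one word for each wire of the circuit, whose $j$th bit belongs to the $j$th finder of the batch. One bitwise instruction evaluates a gate for the whole batch. The random inputs need no rearranging: we simply define the tables of the $j$th finder by the $j$th bits of a sequence of random words. Test outcomes and outputs are moved one bit at a time. The total time is
\[
O\big(\lceil n/\omega\rceil\,\ell_0+nW's\big)=O(\ell_0+n+nW's)=O(W\ell_0).
\]

All fast finders together thus take time $O(KL)$. Undoing $\mathbf P$ and computing $\tau$ take time $O(m)$. A tree takes time $O(B_0L)$. We remove duplicates from $\Lambda$ by radix sort in base $K+1$, which makes $O(1+\log N/\log(K+1))=O(L)$ passes of cost $O(K)$. Peeling and medians take time $O(R(|\Lambda|+GB_1))=O(KL)$. All these bounds hold whether or not recovery succeeds. This completes the proof of Theorem~\ref{thm:core}.

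\section{Conclusion}
For $\ell_2/\ell_2$ recovery, a single system can have $O((k/\epsilon)\log(N/k))$ rows, decoding time linear in the number of rows, column sparsity $O(\log(N/k))$, and polynomially small failure probability. We have not tried to reduce the randomness, and it would be useful to get the same bounds from a seed no longer than the sketch. There is also a gap in the column sparsity for small $\epsilon$: with our number of rows, Theorem~\ref{thm:lower} gives only $\Omega(\log(N/k)/\log(2/\epsilon))$. Finally, we do not know how far below $N^{-c}$ the failure probability can go while the number of rows stays optimal and decoding stays linear.

\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:cluster}}
As in~\cite{LNNT}, we cut spectrally and repair each cut by local moves. We let the two repaired sides overlap, so that no cluster is ever divided, and we work inside small balls.

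The vertices of a cluster $C$ lie in distinct layers, so~\eqref{eq:mix} applies to subsets of $C$. In particular $(1-2\beta)D\le|C|\le D$.

\step{Clusters have small diameter.}
A set $X\subseteq C$ with $|X|\le D/2$ has average degree at most $(1+\beta)d/2$. So it sends at least $d|X|/3$ edges to $C\setminus X$, and has at least $|X|/3$ neighbors there. Balls in $\Gamma[C]$ therefore grow by a factor $4/3$ until they exceed $D/2$ vertices, and any two such balls meet. So every cluster has diameter at most some fixed $r=O(\log D)$. A ball of radius $r$ in $\Gamma$ has at most $d^{r+1}=D^{O(1)}$ vertices. We run the following procedure on the ball around each vertex.

\step{The procedure.}
Given a set $U$, run spectral partitioning on $\Gamma[U]$. If $|U|=1$, or if the cut found has ratio above $\varphi$, report $U$. Otherwise let the cut be $(S_1,S_2)$ with $|S_1|\le|S_2|$. For $j=1,2$, form $S_j^+$ by adding to $S_j$ all its neighbors in $U$, and then repeatedly adding any vertex of $U$ with more than $0.6d$ neighbors in the current set. Recurse on $S_1^+$ and $S_2^+$.

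Let $g\le\varphi|S_1|$ be the number of cut edges. Adding the neighbors adds at most $g$ vertices and leaves a boundary of at most $dg$ edges in $\Gamma[U]$. Each later addition shrinks that boundary. So each side gains at most $(d+1)g\le|S_1|/4$ vertices, and
\[
|S_1^+|^2+|S_2^+|^2\le|S_1|^2+|S_2|^2+\tfrac98|S_1||S_2|<|U|^2.
\]
By induction the recursion has at most $|U|^2$ leaves. It therefore takes time $D^{O(1)}$ per ball.

\step{Clusters are not divided.}
Let $C\subseteq U$ be a cluster, and let $S$ be a side of the cut that contains at least half of $C$. We claim that $C\subseteq S^+$. Put $X=C\setminus S^+$ and $Y=C\setminus S$, so that $X\subseteq Y$ and $|Y|\le D/2$. Suppose $X$ is non-empty. Its vertices have at most $0.6d$ neighbors in $S^+$, and hence at least $0.39d$ in $X$. By~\eqref{eq:mix}, $|X|\ge0.38D$. They have no neighbors in $S$, and hence at least $0.99d$ in $Y$. So $Y$ has average degree at least $0.99\cdot0.76\,d>0.75d$. Then~\eqref{eq:mix} gives $|Y|>D/2$, a contradiction.

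Thus some reported set $U_C$ contains $C$. The minimum cut ratio $h$ of $\Gamma[U_C]$ satisfies $3\sqrt{dh}>\varphi$. Consequently $\min(|C|,|U_C\setminus C|)\le\rho D/h\le\beta D$, which forces $|U_C\setminus C|\le\beta D$.

\step{Choosing disjoint sets.}
From each reported set, repeatedly delete vertices with fewer than $(1-\beta)d$ neighbors in the set. This never deletes a vertex of $C$ from $U_C$. Keep the resulting sets whose size lies between $D/2$ and $(1+\beta)D$. These include the pruned $U_C$ for every cluster $C$. Output a maximal disjoint subfamily, found greedily by marking vertices.

By maximality, some output set $U$ meets the pruned $U_C$. Each vertex of $U\cap U_C$ has at least $(1-2\beta)d$ neighbors in $U\cap U_C$, and these lie in distinct layers. Applying~\eqref{eq:mix} to the layers met by $U\cap U_C$ gives $|U\cap U_C|\ge(1-3\beta)D$. Hence $|U\cap C|\ge(1-4\beta)D$. As $|U|\le(1+\beta)D$, we also have $|U\setminus C|\le5\beta D$. \qed

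\subsection{Proof of Theorem~\ref{thm:lower}}
We follow the Gaussian channel argument of~\cite{PW}. The additional step is to condition on the set of rows that the large entries touch.

Let $q=\lfloor N/k\rfloor\ge256$. We use only the first $kq$ positions, divided into $k$ segments of length $q$. Let $\mathbf s$ have a single $1$ in each segment, at independent uniform places. Let $\mathbf g$ have independent Gaussian entries of mean $0$ and variance $1/(144q)$, and put $\x=\mathbf s+\mathbf g$.

By Markov's inequality, $\norm{\mathbf g}^2\le k/36$ with probability at least $3/4$. Also $\norm{\x-\x_k}\le\norm{\mathbf g}$. So with probability at least $1/2$ we have $\norm{\widehat\x-\mathbf s}^2\le9\norm{\mathbf g}^2\le k/4$. In each segment, guess that the $1$ lies where $\widehat\x$ is largest. A wrong guess contributes at least $1/2$ to $\norm{\widehat\x-\mathbf s}^2$, so the expected number of correct guesses is at least $k/4$. Fix $\bPhi$ and the decoder's coins so that this remains true, and let $\y=\bPhi\x$. The segments of $\mathbf s$ are independent, so Fano's inequality in each segment gives
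\begin{equation}\label{eq:fano}
I(\mathbf s;\y)\ge k\big(\tfrac14\log q-1\big)\ge\tfrac k8\log q.
\end{equation}

Put $r=k\Delta$. Let $J$ be the set of rows that have a non-zero in some column in the support of $\mathbf s$. Then $|J|\le r$, so
\[
H(J)\le\log\binom{m+r}{r}\le r\log\big(e(1+m/r)\big).
\]
Let $\Pi$ be the orthogonal projection onto the row space of $\bPhi$. The matrix is injective on that space, so observing $\y$ is equivalent to observing $\Pi\mathbf s+\Pi\mathbf g$. Given $J$, the vector $\Pi\mathbf s$ lies in the space of those $\mathbf v$ in the row space for which $\bPhi\mathbf v$ is supported on $J$. This space has dimension at most $r$, and the part of $\Pi\mathbf g$ orthogonal to it is independent of everything else.

The covariance matrix of $\mathbf s$ has norm at most $1/q$, so the total variance of $\Pi\mathbf s$ is at most $m/q$. Conditioning on $J$ does not increase it on average. The capacity bound for $r$ Gaussian channels and Jensen's inequality now give
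\[
I(\mathbf s;\y\mid J)\le\frac r2\log\Big(1+\frac{144m}{r}\Big).
\]
Therefore $I(\mathbf s;\y)\le H(J)+I(\mathbf s;\y\mid J)=O(r\log(2+m/r))$. Comparing with~\eqref{eq:fano} proves the first assertion. If $m=O(k\log(N/k))$, then $\lambda=\log(N/k)/\Delta$ satisfies $\lambda=O(\log(2+\lambda))$, so $\lambda=O(1)$. \qed

\end{document}
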